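\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\neb}{\mathcal N}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\lk}{lk}

\title{Virtual specialness does not depend on the cubulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact nonpositively curved cube complex is virtually special if and only if its fundamental group is virtually compact special as an abstract group. No hyperbolicity is assumed. It follows that the compatibility hypothesis can be removed from the relative version of Agol's theorem, and that every cubulation of a virtually compact special group has finite stature.
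\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The word ``special'' is applied both to cube complexes and to groups, and we begin by separating the two uses.

\begin{definition}
A \emph{cubulation} of a group $G$ is a proper and cocompact action of $G$ on a CAT(0) cube complex $Y$. It is \emph{special} if the action is free and $G\backslash Y$ admits a local isometry to the Salvetti complex of a right-angled Artin group. It is \emph{virtually special} if its restriction to some finite index subgroup is special.

The group $G$ is \emph{compact special} if it has a special cubulation, and is \emph{virtually compact special} if it has a compact special subgroup of finite index.
\end{definition}

Up to finite covers, this agrees with the definition of Haglund and Wise \cite{HW08}. The condition on the group asks for one good cubulation. Our main result says that all the others are then good as well.

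\begin{thm}\label{thm:main}
Let $Y$ be a cubulation of a group $G$. Then the following are equivalent.
\begin{enumerate}
\item The group $G$ is virtually compact special.
\item The cubulation $Y$ is virtually special.
\end{enumerate}
\end{thm}

The content is in $(1)\Rightarrow(2)$. It says that if two compact nonpositively curved cube complexes have isomorphic fundamental groups and one of them has a finite special cover, then so does the other.

\begin{definition}
Let $Y$ be a cubulation of $G$. A subgroup $K\le G$ is \emph{convex} in $Y$, or \emph{$Y$-convex}, if it acts cocompactly on a nonempty convex subcomplex of $Y$. Such a subcomplex is a \emph{core} of $K$.
\end{definition}

Virtual specialness of $Y$ amounts to the separability of $Y$-convex subgroups and their double cosets \cite{HW08,Rey23}. The difficulty is that convexity depends on the cubulation. For example, every homomorphism $\alpha:F_2\to\Z$ gives an action of $F_2\times\Z$ on the product of a tree and a line, by $(f,n)(t,s)=(ft,\,s+n+\alpha(f))$. The hyperplane stabilizer $\{(f,-\alpha(f))\}$ is convex for no other choice of $\alpha$. In a general special group, such twisting can occur in many overlapping product subgroups at once. One must also exclude the wild parallelism that occurs for irreducible lattices in products of trees and in the example of \cite{She22}.

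Theorem~\ref{thm:main} was known for hyperbolic groups \cite{HW08}, where by Agol's theorem \cite{Ago13} condition (1) is automatic, and for groups hyperbolic relative to virtually abelian subgroups \cite{Rey23,GM22}. Fioravanti, Levcovitz and Sageev \cite{FLS24} showed that for twistless right-angled Artin groups, and for certain right-angled Coxeter groups, all cubulations have the same convex subgroups. This also implies the theorem for those groups. To our knowledge the theorem is new even for general right-angled Artin and Coxeter groups.

Other criteria for virtual specialness beyond hyperbolic groups, such as those in \cite{HuW24,Rey23,GM22,Li26}, make assumptions on the given cube complex. Theorem~\ref{thm:main} turns some of these into assumptions on the group. In the relative version of Agol's theorem, due to Oreg\'on-Reyes \cite{Rey23} and Groves--Manning \cite{GM22}, each peripheral subgroup is required to act virtually specially on its core. This compatibility is no longer needed.

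\begin{cor}\label{cor:relhyp}
Let $Y$ be a cubulation of a relatively hyperbolic group. Then $Y$ is virtually special if and only if each peripheral subgroup is virtually compact special.
\end{cor}

Following Huang and Wise \cite{HuW24}, a group $G$ has \emph{finite stature} with respect to a collection $\Omega$ of subgroups if, for each $H\in\Omega$, the infinite subgroups obtained by intersecting $H$ with families of conjugates of members of $\Omega$ form finitely many $H$-conjugacy classes. For graphs of groups this depends on the splitting in general. For the cubical splittings of \cite{HuW24} it turns out to depend only on the group.

\begin{cor}\label{cor:stature}
Let $G$ be the fundamental group of a compact nonpositively curved cube complex $Z$.
\begin{enumerate}
\item If $G$ is virtually compact special, then $G$ has finite stature with respect to every finite collection of $\widetilde Z$-convex subgroups, and $\widetilde Z$ has a factor system in the sense of \cite{BHS17}.
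\item Suppose $Z$ splits as a graph of nonpositively curved cube complexes with hyperbolic vertex groups. Then $G$ has finite stature with respect to the vertex groups if and only if $G$ is virtually compact special.
\end{enumerate}
\end{cor}

The proof also shows that two cubulations can differ coarsely only if they already differ on a cyclic subgroup. Having the same convex subgroups is equivalent to inducing the same coarse median structure; see \cite{FLS24}.

\begin{cor}\label{cor:cyclic}
Two cubulations of a virtually compact special group have the same convex subgroups if and only if they have the same convex cyclic subgroups.
\end{cor}

The proof of Theorem~\ref{thm:main} has three parts, and does not use Agol's theorem. Let $X$ be a special cubulation of $G$. In Section~\ref{sec:tame} we show that $Y$ is \emph{tame}. This is a geometric form of finite stature, close to the conditions studied by Hagen and Susse \cite{HS20}. In Section~\ref{sec:compare} we show that a $Y$-convex subgroup can fail to be $X$-convex only by twisting along finitely many conjugacy classes of cyclic subgroups. Here we cone off product regions, as in \cite{Gen21}. In Section~\ref{sec:enlarge} we remove the twisting by adjoining large powers of finitely many elements. The model for this step is the enlargement of a relatively quasiconvex subgroup to a fully quasiconvex one \cite{MMP10}. The enlarged subgroups are $X$-convex, so their double cosets are separable, and we conclude in Section~\ref{sec:special}.

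\section{Preliminaries}

\subsection{Background on cube complexes}
We refer to \cite[Sec~13]{HW08} and \cite[Sec~2]{BHS17} for basic facts about a CAT(0) cube complex $Y$. We identify a subcomplex with its set of vertices. The distance $d(x,y)$ is the number of hyperplanes separating $x$ from $y$. The \emph{interval} $[x,y]$ consists of the vertices on geodesics from $x$ to $y$, and $\neb_r$ denotes the $r$-neighborhood. Halfspaces, intervals, carriers of hyperplanes, and the two sides of a carrier are convex. A convex subcomplex of a product is a product.

\subsubsection{Gates and bridges}
The nearest point projection $\pi_C$ to a convex subcomplex $C$ is its \emph{gate map}. A hyperplane separates $y$ from $\pi_C(y)$ exactly when it separates $y$ from $C$. In particular $\pi_C(y)\in[x,y]$ for all $x\in C$. If $C'$ is also convex, then $\pi_C(C')$ is convex, and the hyperplanes crossing it are those that cross both $C$ and $C'$.

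A \emph{bridge} from $C$ to $C'$ is a pair $(x,y)\in C\times C'$ with $d(x,y)=d(C,C')$. The bridges are the pairs $(x,\pi_{C'}(x))$ with $x\in\pi_C(C')$. The hyperplanes separating the two ends of a bridge are those that separate $C$ from $C'$.

\subsubsection{Parallelism}
Two convex subcomplexes are \emph{parallel} if the same hyperplanes cross them. The union of the subcomplexes parallel to $F$ is a convex product $F\times F^\perp$, in which $F=F\times\{o\}$ for some vertex $o$.

Two ordered pairs of vertices $(x,y)$ and $(x',y')$ are \emph{parallel} if the halfspaces containing $y$ but not $x$ are exactly those containing $y'$ but not $x'$. In that case $(x,x')$ is parallel to $(y,y')$. Moreover, each hyperplane separating $x$ from $x'$ separates $[x,y]$ from $[x',y']$, and crosses each hyperplane separating $x$ from $y$. The vertex $x'$ determines $y'$, and the possible $x'$ form a convex subcomplex $\Par(x,y)$. Any two bridges from $C$ to $C'$ are parallel.

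\subsubsection{Convex subgroups}
Let $Y$ be a cubulation of a torsion-free group $G$, so that the action is free. If $K$ is convex, then every union of finitely many $K$-orbits lies in a core, and every nonempty $K$-invariant convex subcomplex contains a core. By \cite[Thm~H]{Hag08}, $K$ is convex if and only if the intervals between points of a $K$-orbit lie in a bounded neighborhood of that orbit. In particular, convexity is invariant under commensurability.

\begin{lem}\label{lem:gate}
For $i=1,2$, let $C_i$ be a core of $K_i$ with $n_i$ orbits of vertices. Suppose the bridges from $C_1$ to $C_2$ lie in at most $M$ orbits of $G$. Then $K_1\cap K_2$ has at most $Mn_1n_2$ orbits of vertices in $\pi_{C_1}(C_2)$.
\end{lem}

\begin{proof}
Suppose bridges $(x,y)$ and $(x',y')$ satisfy $x'=k_1x$, $y'=k_2y$ and $(x',y')=g(x,y)$, where $k_i\in K_i$. As the action is free, $k_1=g=k_2$.
\end{proof}

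Some such $M$ always exists, since all bridges have the same length. Hence $K_1\cap K_2$ is convex, and it is nontrivial if infinitely many hyperplanes cross both cores.

For $g\ne1$, let $\HH(g)$ be the set of hyperplanes $h$ such that one halfspace of $h$ contains $g^nx$, and the other contains $g^{-n}x$, for all large $n$. Such an $h$ has infinite $\gen g$-orbit, and only finitely many of its translates separate two given vertices. So $\HH(g)$ does not depend on the vertex $x$, and is unchanged on passing to a power of $g$. Every member of $\HH(g)$ crosses every nonempty $g$-invariant convex subcomplex. The set $\HH(g)$ consists of finitely many $\gen g$-orbits and is preserved by the centralizer $Z(g)$. Throughout, a \emph{power} has nonzero exponent.

\subsection{Special cubulations}\label{subsec:special}
From now on $G$ has a special cubulation $X$, and $Y$ is an arbitrary cubulation of $G$, possibly equal to $X$. Let $n_X$ be the number of orbits of vertices in $X$. The \emph{rank} of $G$ is the largest rank of a free abelian subgroup. An $X$-convex subgroup is compact special, as it acts specially on its core.

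The group $G$ lies in a right-angled Artin group. It is therefore linear, and by \cite{Bau81} any two of its elements either commute or freely generate a free group. We use this as follows.

\begin{lem}\label{lem:roots}
Two elements $g,h\in G$ commute if a power of $g$ commutes with a power of $h$, or if a power of $g$ commutes with $h^jgh^{-j}$ for some $j\ne0$.
\end{lem}

We regard $X$ as a convex subcomplex of the universal cover of the Salvetti complex, so that edges and hyperplanes of $X$ are \emph{labelled} by Artin generators. Crossing hyperplanes have distinct commuting labels. For a set $\Lambda$ of labels, let $\lk\Lambda$ be the set of labels outside $\Lambda$ that commute with all of $\Lambda$. Let $X_\Lambda(x)$ be the convex subcomplex reached from $x$ along edges with labels in $\Lambda$. Its stabilizer has at most $n_X$ orbits of vertices in it.

If $\Lambda'\subset\lk\Lambda$, then $X_{\Lambda\cup\Lambda'}(x)=X_\Lambda(x)\times X_{\Lambda'}(x)$. We call this a \emph{standard product}. It is \emph{large} if each factor has more than $n_X$ vertices. The stabilizers $U,V$ of the two factors are then nontrivial, commute, and intersect trivially, and $U\times V$ acts cocompactly on the product. There are finitely many $G$-orbits of standard products. Finally, if $\Lambda$ is the set of labels of the hyperplanes separating $x$ from $y$, then
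\begin{equation}\label{eq:par}
\Par(x,y)=X_{\lk\Lambda}(x).
\end{equation}

\subsection{Directions and centralizers}
Results close to those of this subsection appear in \cite[Sec~2]{FLS24}. We include proofs of the forms we need.

\begin{lem}\label{lem:split}
Let $K$ be $Y$-convex and let $F$ be a minimal core of $K$. Then $KZ(K)$ has a core $F\times E\subset F\times F^\perp$, and preserves the product decomposition. It has a finite index subgroup $K'\times K^\perp$, where $K'$ has finite index in $K$ and acts trivially on $E$, and $K^\perp$ is the kernel of the action of $Z(K)$ on the factor $F$. If $K$ acts trivially on $F^\perp$, then $E=F^\perp$.
\end{lem}

\begin{proof}
For $c\in Z(K)$, the complex $cF$ is also a minimal core. So $\pi_F(cF)=F$ and $\pi_{cF}(F)=cF$, and the two are parallel. Thus $KZ(K)$ acts on $F\times F^\perp$ preserving the factors. The action of $Z(K)$ on $F$ descends to the finite complex $K\backslash F$. A finite index subgroup of $Z(K)$ therefore acts on $F$ by deck transformations, that is, as central elements of $K$. Hence $(K\cap Z(K))K^\perp$ has finite index in $Z(K)$.

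Let $E$ be the convex hull of the set of vertices of $F^\perp$ fixed by $K$. If $e,e'$ are fixed, then $K$ permutes the finitely many halfspaces containing $e'$ but not $e$, preserving inclusion. The hyperplanes in one orbit pairwise cross, so each orbit has at most $\dim Y$ elements. Let $K'$ be the intersection of the subgroups of $K$ of index at most $\dim Y$. It has finite index and fixes $E$ pointwise.

Choose $x\in F$ and generators $k_1,\dots,k_n$ of $K'$. For $e\in E$, the tuples $\big((x,e),k_1(x,e),\dots,k_n(x,e)\big)$ have bounded diameter, so they lie in finitely many $G$-orbits. An element taking one tuple to another commutes with each $k_i$, and so lies in $Z(K')=Z(K)$ by Lemma~\ref{lem:roots}. Hence $Z(K)$ acts cocompactly on $E$, and the lemma follows.
\end{proof}

The subgroup $K^\perp$ is $Y$-convex. It depends on the cubulation, and we write $K^\perp_Y$ when this matters.

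\begin{definition}
A \emph{direction} of $Y$ is an element $z\neq1$ that generates a convex subgroup and translates along a bi-infinite geodesic. We write $L_z$ for the convex hull of this geodesic.
\end{definition}

Every element $g\ne1$ has a power that translates along a geodesic \cite{Hag23}, so every nontrivial convex cyclic subgroup contains a direction. The hyperplanes crossing $L_z$ are exactly those of $\HH(z)$, so $L_z$ is a minimal core of $\gen z$. By Lemma~\ref{lem:split}, $Z(z)$ is convex and acts on $L_z$ as a group containing $\gen z$ as a central subgroup of finite index. We obtain a homomorphism
$$\tau_z:Z(z)\to\Q,\qquad \tau_z(g)=m/n\ \text{ if $g^n$ acts on $L_z$ as $z^m$}.$$
It depends only on the action on the halfspaces of $\HH(z)$, so it can be computed in a core of any convex subgroup containing $z$ and $g$.

\begin{lem}\label{lem:component}
If $g\in Z(z)$ and $\tau_z(g)\ne0$, then $\HH(z)\subset\HH(g)$ and $Z(g)\le Z(z)$.
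\end{lem}

\begin{proof}
The first claim holds because a power of $g$ acts on $L_z$ as a power of $z$. An element $h\in Z(g)$ permutes the finitely many $\gen g$-orbits in $\HH(g)$, and $\HH(z)$ is a union of such orbits. So a power $h^j$ preserves $\HH(z)$. Then $\gen z\cap h^j\gen zh^{-j}\ne1$ by Lemma~\ref{lem:gate}, and $h\in Z(z)$ by Lemma~\ref{lem:roots}.
\end{proof}

An abelian subgroup is \emph{highest} if none of its finite index subgroups lies in an abelian subgroup of larger rank. The cubical flat torus theorem \cite[Thm~3.6]{WW17} states that a highest abelian subgroup of rank $p$ has a core that is a product of $p$ quasi-lines.

\begin{lem}\label{lem:abelian}\
\begin{enumerate}
\item Every convex abelian subgroup has a finite index subgroup $\gen{z_1}\times\dots\times\gen{z_p}$, with each $z_i$ a direction. This subgroup has a core $C_1\times\dots\times C_p$ in which $z_i$ acts only on $C_i$.
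\item Every $g\ne1$ has a power $\prod z_i^{n_i}$, where the $z_i$ are commuting directions with $\tau_{z_i}(g)\ne0$.
\item The centralizer of any subset of $G$ is convex.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply the cubical flat torus theorem to the action of the subgroup on its core. A finite index subgroup preserves each quasi-line $C_i$ \cite[Prop~2.6]{CS11} and its ends. The signed translation lengths are rational by \cite{Hag23}, and embed this subgroup as a lattice in $\Q^p$. So there is $z_i$ with unbounded orbits on $C_i$ and bounded orbits on each other $C_j$. As $z_i$ commutes with $z_j$, which is cocompact on $C_j$, it has finite order on $C_j$. Now pass to powers.

(2) By Lemma~\ref{lem:roots}, an abelian subgroup of maximal rank among those containing $g$ is highest, and hence convex. Apply (1), and discard the $z_i$ with exponent zero.

(3) With the notation of (2), Lemmas~\ref{lem:component} and~\ref{lem:roots} give $Z(g)=\bigcap Z(z_i)$, which is convex. In a linear group, every centralizer is the centralizer of a finite set.
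\end{proof}

\subsection{Product subgroups}\label{subsec:product}

\begin{definition}\label{def:product}
A \emph{product subgroup} of $G$ is a subgroup $P=BZ(B)$, where $B\ne1$ is a centralizer and one of the following holds.
\begin{enumerate}
\item[(a)] $B$ is abelian and $P$ contains $\Z^2$.
\item[(b)] $B$ has trivial center and $Z(B)\ne1$.
\end{enumerate}
\end{definition}

By Lemmas~\ref{lem:split} and~\ref{lem:abelian}, product subgroups are convex in every cubulation. In case (b), $B^\perp=Z(B)$ up to finite index, and both $B$ and $Z(B)$ are compact special of smaller rank than $G$. In case (a), $B_X^\perp$ is compact special of smaller rank than $G$, and both $B^\perp_X$ and $B^\perp_Y$ embed in $P/B$ with finite index.

If $U,V$ are nontrivial commuting subgroups with $U\cap V=1$, then $UV$ lies in a product subgroup. Indeed, take $B=Z(V)$ if this group has trivial center, and take $B$ to be its center otherwise.

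Let $Q_1,\dots,Q_t$ represent the orbits of large standard products in $X$. For each $i$ we fix a product subgroup $P_i$ containing the stabilizers of both factors of $Q_i$.

\section{Tame cubulations}\label{sec:tame}

\subsection{Tameness and stature}

\begin{definition}
A cubulation of $G$ is \emph{$M$-tame} if each parallelism class of pairs of vertices meets at most $M$ orbits of $G$. It is \emph{tame} if it is $M$-tame for some $M$.
\end{definition}

Tameness is unchanged on passing between a group and a finite index subgroup, and a product of tame cubulations is a tame cubulation of the product group.

If one core of a subgroup $K$ is a tame cubulation of $K$, then all cores are. To see this, it suffices to compare cores $C\subset C'$. Tameness clearly passes from $C'$ to $C$. It passes from $C$ to $C'$ because $\pi_C:C'\to C$ is equivariant, has fibers of bounded size, and takes parallel pairs to parallel pairs.

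\begin{lem}\label{lem:uniform}
Let $Y$ be tame, and let $C'$ be a core of $K'$.
\begin{enumerate}
\item For each core $C$ of a convex subgroup $K$, there is $M'$ such that for all $g\in G$ the group $K\cap gK'g^{-1}$ has at most $M'$ orbits of vertices in $\pi_C(gC')$.
\item For each direction $z$ there are $T_0,N_0>0$ with the following property. If $z'$ is conjugate to $z^{\pm1}$ and more than $T_0$ hyperplanes of $\HH(z')$ cross $gC'$, then $(z')^{N_0}\in gK'g^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since bridges are parallel, (1) follows from Lemma~\ref{lem:gate}. For (2) we may assume $z'=z$, and we apply (1) with $C=L_z$. If more than $M'$ hyperplanes cross $\pi_{L_z}(gC')$, then $\gen z\cap gK'g^{-1}=\gen{z^m}$ with $m\geq 1$. It follows that $\pi_{L_z}(gC')=L_z$, so $m\le M'$. Take $T_0=M'$ and $N_0=M'!$.
\end{proof}

\subsection{Specialness of the group implies tameness}

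\begin{thm}\label{thm:tame}
Every cubulation of a virtually compact special group is tame.
\end{thm}

We argue by induction on the rank, the case of rank $0$ being trivial. After passing to a finite index subgroup, we are in the setting of Section~\ref{subsec:special}.

We first note that \emph{every $Y$-core of a product subgroup $P=BZ(B)$ is tame}. It suffices to consider the core $F\times E$ of Lemma~\ref{lem:split}. The group $B_Y^\perp$ is virtually compact special of smaller rank, so $E$ is tame. In case (b) the same reasoning applies to $F$. In case (a), Lemma~\ref{lem:abelian}.(1) reduces the tameness of $F$ to that of cubulations of $\Z$, and $\Z$ has smaller rank than $G$.

Given a pair $(x,y)$ in $Y$ and $v\in\Par(x,y)$, write $(v,v^+)$ for the pair parallel to $(x,y)$.

\begin{lem}\label{lem:key}
There is $R$ with the following property. For every pair $(x,y)$, every geodesic of length $R$ in $\Par(x,y)$ has distinct vertices $v,v'$ such that $(v,v^+)$ and $(v',v'^+)$ are in the same $G$-orbit.
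\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:tame} from Lemma~\ref{lem:key}]
The stabilizer of the parallelism class of $(x,y)$ acts on $\Par(x,y)$. Two vertices are in the same orbit exactly when their pairs are in the same $G$-orbit. Let $u$ be closest to $x$ in its orbit. A geodesic from $x$ to $u$ cannot have two vertices in the same orbit, since otherwise a translate of $u$ would be closer to $x$. So $d(x,u)<R$. The number of orbits is thus bounded by the maximal size of an $R$-ball in $Y$.
\end{proof}

The rest of this section proves Lemma~\ref{lem:key}. The idea is to find a subsegment along which the labels seen in $X$ are the same at two very different scales. Either its parallel copies cannot move far, or they are all trapped in the core of one product subgroup, where induction applies.

\subsubsection{The choice of scales}
Fix an equivariant map $\phi:Y\to X$ on vertices, and an integer $\lambda\ge1$ such that
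$$d(y,y')/\lambda-\lambda\le d(\phi y,\phi y')\le\lambda\, d(y,y').$$
Let $\nu$ be the number of labels. Put $\kappa=\lambda(\nu+\lambda)$ and $c_0=2^\nu\kappa$. For $k\ge1$, put
$$c(k)=10\lambda c_0k,\qquad c'(k)=\lambda\big(2c(k)+n_X+\lambda\big).$$
For each $i$, the set $\phi^{-1}(\neb_{c(k)}(Q_i))$ is cocompact under a subgroup of $P_i$. Choose a $Y$-core $D_i(k)$ of $P_i$ containing it, and a $Y$-core $D'_i(k)$ of $P_i$ containing $\neb_1(D_i(k))$. Choose an integer $M(k)>c'(k)$ such that:
\begin{itemize}
\item each $D'_i(k)$ is an $M(k)$-tame cubulation of $P_i$;
\item the pairs in $Y$ at distance at most $c'(k)$ lie in at most $M(k)$ orbits of $G$.
\end{itemize}
Define $k_0=1$ and $k_s=8\lambda M(k_{s-1})\,k_{s-1}$ for $1\le s\le\nu$. Finally, let $R=\kappa k_\nu$.

\subsubsection{Blocks}
Let $y_0,\dots,y_R$ be a geodesic in $\Par(x,y)$. At least $\nu k_\nu$ hyperplanes of $X$ separate $\phi y_0$ from $\phi y_R$, so $k_\nu$ of them have the same label and are disjoint. Call these $u_1,\dots,u_{k_\nu}$. Name their halfspaces so that $\phi y_0\in u_i^-$ and $u_1^+\supset u_2^+\supset\cdots$. Let $t_i$ be the first time at which $\phi y_{t_i}\in u_i^+$, so that $t_1\le t_2\le\cdots$.

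For each $s$, divide the indices into consecutive \emph{blocks of level $s$}, each with $k_s$ elements. For a block $\beta=\{i,\dots,j\}$ we make three definitions.
\begin{itemize}
\item The \emph{duration} of $\beta$ is $t_j-t_i$.
\item $\Lambda(\beta)$ is the set of labels of the hyperplanes separating $u_i^-$ from $u_j^+$.
\item $\Gamma(\beta)=\pi_{u_i^-}(u_j^+)$.
\end{itemize}
A pair parallel to a bridge from $u_i^-$ to $u_j^+$ is again such a bridge. So by \eqref{eq:par}, $\Gamma(\beta)=X_{\lk\Lambda(\beta)}(p)$ for any $p\in\Gamma(\beta)$. Since $\pi_{u_i^-}(q)\in[p,q]$ whenever $p\in u_i^-$, we also have
\begin{equation}\label{eq:near}
d(p,\Gamma(\beta))\le d(p,q)\qquad\text{for all }p\in u_i^-\text{ and }q\in u_j^+.
\end{equation}

A block of level $s$ is \emph{quick} if its duration is at most $2^{\nu-s}\kappa k_s$. The block of level $\nu$ is quick. The \emph{subblocks} of a block of level $s$ are the blocks of level $s-1$ contained in it. Their durations sum to at most its duration, so at least half of the subblocks of a quick block are quick. The label set of a subblock is nonempty and is contained in that of the block.

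Starting at level $\nu$, pass to a quick subblock with a strictly smaller label set for as long as this is possible. There are at most $\nu-1$ such steps. We arrive at a quick block $\beta_0$ of level $s\ge1$, all of whose quick subblocks have label set $\Lambda=\Lambda(\beta_0)$. Put
$$k=k_{s-1},\qquad M=M(k),\qquad n=k_s/k=8\lambda M.$$
Then $\beta_0$ has duration at most $c_0kn$. It has at least $n/2$ quick subblocks, each of duration at most $c_0k$.

Let $(p,q)$ be a bridge between the two halfspaces that define $\Gamma(\beta_0)$, and put
$$Q=X_\Lambda(p)\times X_{\lk\Lambda}(p).$$
The first factor has more than $n_X$ vertices, since it contains $[p,q]$. Let $\beta=\{i,\dots,j\}$ be a quick subblock. The vertex $p'=\pi_{u_i^-}(q)$ lies in $\Gamma(\beta)$ and in $[p,q]\subset X_\Lambda(p)$. Hence
\begin{equation}\label{eq:slice}
\Gamma(\beta)=X_{\lk\Lambda}(p')=\{p'\}\times X_{\lk\Lambda}(p)\subset Q.
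\end{equation}

Let $a=y_{t_i-1}$, where $i$ is the first index of the first quick subblock of $\beta_0$. Let $b=y_{t_j}$, where $j$ is the last index of the last one. Every hyperplane $u_l$ of a quick subblock has $\phi a\in u_l^-$ and $\phi b\in u_l^+$. Thus
$$4M=n/(2\lambda)\le d(a,b)\le 2c_0kn.$$
By \eqref{eq:near} and \eqref{eq:slice}, both $\phi a$ and $\phi b$ lie in $\neb_{c(k)}(Q)$. Likewise $\phi([a,b])$ meets $\neb_{c(k)}(\Gamma(\beta))$ for each quick subblock $\beta$.

\begin{lem}\label{lem:copy}
Suppose $(a',b')$ is parallel to $(a,b)$ and $d(a,a')\le M$. Then $\phi([a',b'])$ meets $\neb_{c(k)}(\Gamma(\beta))$ for some quick subblock $\beta$ of $\beta_0$.
\end{lem}

\begin{proof}
We have $d(b,b')=d(a,a')$, so at most $2\lambda M=n/4$ hyperplanes separate $\phi a$ from $\phi a'$ or $\phi b$ from $\phi b'$. Hence at least $n/4$ quick subblocks consist entirely of hyperplanes $u_l$ with $\phi a'\in u_l^-$ and $\phi b'\in u_l^+$. Measure their durations along a geodesic from $a'$ to $b'$. These sum to at most $2c_0kn$, so one of them is at most $8c_0k$. For this subblock, \eqref{eq:near} gives a vertex of $\phi([a',b'])$ within $\lambda(8c_0k+1)\le c(k)$ of $\Gamma(\beta)$.
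\end{proof}

\subsubsection{Conclusion}
\begin{proof}[Proof of Lemma~\ref{lem:key}]
There are more than $M$ vertices $v$ of our geodesic between $a$ and $b$. It suffices to show that their pairs $(v,v^+)$ lie in at most $M$ orbits. Note that $(a^+,b^+)$ is parallel to $(a,b)$, and that $v^+\in[a^+,b^+]$.

\emph{Case 1: $Q$ is not large.} By \eqref{eq:slice}, each quick subblock $\beta$ has $\Gamma(\beta)$ of diameter less than $n_X$. Let $(a',b')$ be as in Lemma~\ref{lem:copy}. Then $\phi([a,b])$ and $\phi([a',b'])$ come within $2c(k)+n_X$ of each other, and so
$$d(a,a')\le d([a,b],[a',b'])\le c'(k)<M.$$
Since $\Par(a,b)$ is connected, all of it lies within $c'(k)$ of $a$. Thus $d(v,v^+)=d(a,a^+)\le c'(k)$, and we are done by the choice of $M$.

\emph{Case 2: $Q$ is large.} After translating, we may assume $Q=Q_i$. Write $D=D_i(k)$ and $D'=D'_i(k)$. Then $a,b\in D$, so every hyperplane separating $a$ from $b$ crosses $D$. Consequently, if $(a',b')$ is parallel to $(a,b)$ and $[a',b']$ meets $D$, then $[a',b']\subset D$. The same holds for $D'$.

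We claim that $\Par(a,b)\subset D$. By connectedness, it suffices to show that each $a'\in\Par(a,b)\cap D'$ lies in $D$. The set $\Par(a,b)\cap D'$ is connected, and the stabilizer in $P_i$ of the parallelism class of $(a,b)$ has at most $M$ orbits in it. So there is $g\in P_i$ such that $(ga',gb')$ is parallel to $(a,b)$ and $d(a,ga')\le M$. By Lemma~\ref{lem:copy} and \eqref{eq:slice}, the interval $[ga',gb']$ meets $D$. Hence $ga'\in D$, and so $a'\in D$. This proves the claim.

It follows that $[a^+,b^+]\subset D$. The pairs $(v,v^+)$ are therefore parallel pairs in the $M$-tame complex $D'$, and they lie in at most $M$ orbits.
\end{proof}

\section{Comparing convex subgroups}\label{sec:compare}

\begin{definition}
A direction $w$ of $X$ is \emph{active} for a subgroup $K$ if $\tau_w(K\cap Z(w))\ne0$. Here $\tau_w$ is computed in $X$.
\end{definition}

This section is devoted to the following criterion.

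\begin{prop}\label{prop:compare}
There is a set $\WW$ of directions of $X$, consisting of finitely many conjugacy classes, with the following property. Let $K$ be $Y$-convex, and suppose $K$ contains a power of each $w\in\WW$ that is active for $K$. Then $K$ is $X$-convex.
\end{prop}

We again use induction on the rank of $G$, the case of rank $0$ being trivial.

\subsection{The choice of $\WW$}
For each $P=P_i=BZ(B)$ we list finitely many conjugacy classes of directions, and we let $\WW$ be their union. Let $F\times E$ be the $Y$-core of $P$ given by Lemma~\ref{lem:split}.

In case (b) of Definition~\ref{def:product}, we list the directions provided by induction for $B$ and for $Z(B)$, each acting on an $X$-core and on a $Y$-core.

In case (a), let $G'=B_X^\perp$. By Lemmas~\ref{lem:split} and~\ref{lem:abelian}, $P$ has a finite index subgroup
$$P^0=\gen{w_1}\times\dots\times\gen{w_p}\times G'$$
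that acts factor by factor on a product core in $X$, where the $w_j\in B$ are directions of $X$. On $P^0$, the map $\tau_{w_j}$ is the exponent of $w_j$. The group $B$ acts on $E$ through a finite group, so $E$ is a cubulation of $G'$. We list $w_1,\dots,w_p$, together with the directions provided by induction for $G'$ acting on its $X$-core and on $E$.

For the rest of this section, $K$ satisfies the hypotheses of Proposition~\ref{prop:compare}.

\begin{lem}\label{lem:KcapP}
If $P$ is conjugate to some $P_i$, then $K\cap P$ is $X$-convex.
\end{lem}

\begin{proof}
The hypotheses on $K$ are invariant under conjugation, so we may assume $P=P_i$. The group $K\cap P$ is $Y$-convex, and thus has a core $C_1\times C_2\subset F\times E$.

In case (b), the stabilizer of $C_1\times C_2$ in $B'\times B^\perp$ is a product, and it is commensurable with $K\cap P$. So $K\cap P$ is commensurable with $(K\cap B)\times(K\cap Z(B))$. Each factor is $Y$-convex, and hence $X$-convex by induction. Their product is $X$-convex by Lemma~\ref{lem:split} applied in $X$.

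In case (a), for each $j$ either the exponent of $w_j$ vanishes on $K\cap P^0$, or $K$ contains a power of $w_j$. So $K\cap P$ has a finite index subgroup $A\times(K\cap G')$, where $A$ is generated by powers of some of the $w_j$. Since $A$ acts on $E$ through a finite group, $K\cap G'$ acts cocompactly on $C_2\subset E$. By induction $K\cap G'$ is $X$-convex, and hence so is $A\times(K\cap G')$.
\end{proof}

\subsection{Coning off}
Choose an $X$-core $D_i$ of $P_i$ containing $Q_i$. Let $\DD$ be the locally finite family of translates $gD_i$, indexed by the cosets $gP_i$. Let $\widehat X$ be the graph obtained from the $1$-skeleton of $X$ by joining any two vertices that lie in a common member of $\DD$. Denote its metric by $\hat d$.

\begin{lem}\label{lem:tripod}
Let $x,y,z\in X$ and $p\in[x,y]$. Let $q$ and $q'$ be the gates of $p$ in $[x,z]$ and $[z,y]$. Then $p\in[q,q']$. Moreover, either $d(p,q)<n_X$, or $d(p,q')<n_X$, or $p,q,q'$ lie in a common member of $\DD$.
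\end{lem}

\begin{proof}
A hyperplane separating $p$ from $q$ separates $\{p,y\}$ from $\{x,z\}$. A hyperplane separating $p$ from $q'$ separates $\{p,x\}$ from $\{y,z\}$. The two families are disjoint, so $p\in[q,q']$. Each member of the first family crosses each member of the second, so $p,q,q'$ lie in a standard product. It is large if both distances are at least $n_X$.
\end{proof}

We use the following criterion of Bowditch \cite[Prop~3.1]{Bow14}. Suppose that each pair of vertices $x,y$ of a connected graph is assigned a connected subgraph $\mathcal L(x,y)$ containing them. Suppose that, for some $h$, we always have $\mathcal L(x,y)\subset\neb_h(\mathcal L(x,z)\cup\mathcal L(z,y))$, and that $\mathcal L(x,y)$ has diameter at most $h$ when $x,y$ are equal or adjacent. Then the graph is hyperbolic, and $\mathcal L(x,y)$ is at uniformly bounded Hausdorff distance from every geodesic joining $x$ to $y$.

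By Lemma~\ref{lem:tripod} and the convexity of the members of $\DD$, the criterion applies to $\widehat X$ with $\mathcal L(x,y)=[x,y]$.

Let $S\subset X$ be a $K$-orbit. For $r>0$, let $\widehat S$ be the graph on $S$ in which two points are joined if they are within distance $r$ of each other, or if both are within distance $r$ of one member of $\DD$. The next lemma is where the tameness of $Y$ is used.

\begin{lem}\label{lem:retract}
For large $r$, we have $d_{\widehat S}\le\hat d\le(2r+1)\,d_{\widehat S}$ on $S$.
\end{lem}

\begin{proof}
The second inequality is clear. For the first, let $C$ be a $Y$-core of $K$. Choose a $G$-equivariant map $\psi:X\to Y$ with $\psi(S)\subset C$, and a $K$-equivariant map $\theta:C\to S$ such that $\theta\psi$ is the identity on $S$. Both are Lipschitz. Then $\rho=\theta\pi_C\psi$ is a Lipschitz retraction $X\to S$. It suffices to find $r$ such that $\rho$ maps each member of $\DD$ into the $r$-neighborhood of a member of $\DD$.

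Let $C_i$ be a $Y$-core of $P_i$ containing $\psi(D_i)$. By Theorem~\ref{thm:tame} and Lemma~\ref{lem:uniform}.(1), the group $U=K\cap gP_ig^{-1}$ has a uniformly bounded number of orbits in the connected complex $\pi_C(gC_i)$. Let $x$ be the $\theta$-image of a vertex of that complex. Then $\rho(gD_i)$ lies uniformly close to $Ux$, and $U$ is generated by elements that move $x$ a uniformly bounded distance.

Up to the action of $G$, only finitely many pairs $(U,x)$ therefore arise. For each of them, $U$ lies in a conjugate of some $P_i$, so $Ux$ lies within finite distance of a member of $\DD$. Taking the maximum of these finitely many distances gives the result.
\end{proof}

We fix such an $r$.

\subsection{Conclusion}

\begin{lem}\label{lem:bounded}
For each $m$ there is $s_m$ such that $[x,y]\subset\neb_{s_m}(S)$ whenever $x,y\in S$ and $d_{\widehat S}(x,y)\le m$.
\end{lem}

\begin{proof}
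We first claim that for each $s$ there is $s'$ such that $[q,q']\subset\neb_{s'}(S)$ whenever $D\in\DD$ and $q,q'\in\neb_s(S)\cap\neb_s(D)$. This intersection is nonempty for only finitely many $K$-orbits of members $D$. Let $P$ be the conjugate of $P_i$ corresponding to $D$. Two points of the intersection that are in the same $K$-orbit and the same $P$-orbit are in the same $(K\cap P)$-orbit. So the intersection has finitely many $(K\cap P)$-orbits. By Lemma~\ref{lem:KcapP} it lies in an $X$-core of $K\cap P$, and this core lies within finite distance of $S$. This proves the claim.

The case $m=1$ follows. For $m>1$, choose $z\in S$ with $d_{\widehat S}(x,z)\le m-1$ and $d_{\widehat S}(z,y)\le1$, and apply Lemma~\ref{lem:tripod} to $p\in[x,y]$. By induction $q,q'\in\neb_s(S)$, where $s=\max(s_1,s_{m-1})$. Either $p\in\neb_{s+n_X}(S)$, or the claim applies to $q,q'$ and gives $p\in\neb_{s'}(S)$.
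\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Let $x_0,\dots,x_m$ be a geodesic in $\widehat S$. By Lemma~\ref{lem:retract} it is a uniform quasigeodesic in $\widehat X$, and $\hat d(x_i,x_j)\ge|i-j|$. By Bowditch's criterion and the Morse lemma, there is a uniform integer $\delta$ such that each $[x_i,x_j]$ lies within $\hat d$-distance $\delta$ of $\{x_i,\dots,x_j\}$.

Let $p\in[x_0,x_m]$, and choose $k$ with $\hat d(p,x_k)\le\delta$. Put $T=2\delta+2n_X+2$, $i=\max(0,k-T)$ and $j=\min(m,k+T)$.

If $i>0$, every point of $[x_0,x_i]$ is at $\hat d$-distance at least $2n_X+2$ from $p$. Lemma~\ref{lem:tripod} with $z=x_i$ then gives $p'\in[x_i,x_m]$ with $d(p,p')<n_X$. If $i=0$, take $p'=p$. If $j<m$, every point of $[x_j,x_m]$ is at $\hat d$-distance at least $n_X+2$ from $p'$. Lemma~\ref{lem:tripod} with $z=x_j$ then shows that $p'$ is within $n_X$ of $[x_i,x_j]$, and this is trivially true if $j=m$.

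By Lemma~\ref{lem:bounded}, $d(p,S)\le 2n_X+s_{2T}$. So intervals between points of $S$ stay uniformly close to $S$, and $K$ is $X$-convex.
\end{proof}

\section{Enlarging convex subgroups}\label{sec:enlarge}

By Theorem~\ref{thm:tame}, $Y$ is $M$-tame for some $M$. Let $z$ be a direction of $Y$ and let $L=L_z$. For $x\in L$ and $e\in L^\perp$, the pairs $\big((z^ix,o),(z^ix,e)\big)$ with $0\le i\le M$ are parallel. Two of them lie in one $G$-orbit, and the element relating them is a power $z^j$ with $1\le j\le M$ that fixes $e$. Hence $z^{M!}$ acts trivially on $L^\perp$.

We call $z$ \emph{straight} if it acts trivially on $L^\perp$. Thus every direction has a straight power. If $z$ is straight, then $L\times L^\perp$ is a core of $Z(z)$ by Lemma~\ref{lem:split}.

\subsection{Attaching one direction}

\begin{lem}\label{lem:attach}
Let $z$ be a straight direction of $Y$. Let $K$ be a $Y$-convex subgroup such that $K\cap\gen z=1$ and each element of $K\cap Z(z)$ acts on $L_z$ as an element of $\gen z$. Fix $y_0\in Y$ and $T>0$. Then the following hold for all large even $N$.
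\begin{enumerate}
\item $K_1=\gen{K,z^N}$ is $Y$-convex.
\item $K_1$ acts without inversion on a tree, transitively on vertices. There is a vertex $v$ with stabilizer $K$, whose neighbors are the vertices $kz^{\pm N}v$ with $k\in K$.
\item For each neighbor $v'=kz^{\pm N}v$, at least $T$ hyperplanes of $k\HH(z)$ separate
$$\{gy_0: g\in K_1,\ v'\in[v,gv]\}\quad\text{from}\quad\{gy_0: g\in K_1,\ v'\notin[v,gv]\}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=L_z$, $\Pi=L\times L^\perp$, $\pi=\pi_L$ and $K_z=K\cap Z(z)$. Let $C$ be a core of $K$ that contains $y_0$ and meets $L$.

\emph{Step 1: Projections to $L$.} Let
$$B=\pi(C)\cup\bigcup_{k\in K-K_z}\pi(k\Pi).$$
We claim that $B$ is finite. The set $\pi(C)$ is finite by Lemma~\ref{lem:gate}. For $k\in K-K_z$, no power of $z$ lies in $kZ(z)k^{-1}$, by Lemma~\ref{lem:roots}. So the sets $\pi(k\Pi)$ have uniformly bounded diameter by Lemma~\ref{lem:uniform}.(2). Each of them meets $\pi(C)$, since $k\Pi$ meets $C$. This proves the claim. As $K_z$ preserves $\pi(C)$ and acts on $L$ by elements of $\gen z$, it acts trivially on $L$.

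Next, there is $T_1$ such that any hyperplane $h$ crossing more than $T_1$ members of $\HH(z)$ crosses $\Pi$. Indeed, Lemma~\ref{lem:uniform}.(2), applied to the finitely many orbits of carriers, shows that a power of $z$ stabilizes $h$. So $h\notin\HH(z)$, and all of $\HH(z)$ crosses $h$. The gate images of $L$ in the two sides of the carrier of $h$ are then parallel to $L$, and so both lie in $\Pi$.

Call a vertex of $L$ \emph{far} if its distance from $B$ exceeds $T_1$.

\emph{Step 2: The hull.} Let $C^\sharp$ be the convex hull of $C\cup KL$. It is $K$-invariant, and $C^\sharp\cap\Pi=L\times E$ for some convex $E\subset L^\perp$. We claim that
\begin{equation}\label{eq:far}
p\in C^\sharp\text{ and $\pi(p)$ far}\quad\Longrightarrow\quad p\in L\times E.
\end{equation}
Otherwise some halfspace $h^+$ contains $p$ and misses $\Pi$. Since $p\in C^\sharp$, this halfspace contains a point $q$ of $C$ or of some $kL$ with $k\notin K_z$. Then $\pi(q)\in B$, so more than $T_1$ members of $\HH(z)$ separate $p$ from $q$. These cross both $h^+$ and $L$, so they cross $h$. Then $h$ crosses $\Pi$, a contradiction.

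\emph{Step 3: Truncation.} Fix $h_0\in\HH(z)$ and put $h_j=z^jh_0$. Let $h_j^+$ be the halfspace containing the attracting end of $L$, and let $h_j^-$ be the other. Since $\gen z$ is cocompact on $L$, the carrier $\Sigma_j$ of $h_j$ in $L$ is finite, as is $L\cap h_i^+\cap h_j^-$ for all $i,j$. Write $N=2m$, and take $m\ge 4T+4$ so large that:
\begin{itemize}
\item $\Sigma_m$ and $\Sigma_{-m}$ are disjoint and consist of far vertices;
\item $B\cup\Sigma_m\subset h_{-m}^+$ and $B\cup\Sigma_{-m}\subset h_m^-$;
\item for $m/4\le j\le m/2$, the hyperplane $h_{j}$ separates $\Sigma_{m}$ from $B\cup\Sigma_{-m}$, and $h_{-j}$ separates $\Sigma_{-m}$ from $B\cup\Sigma_m$.
\end{itemize}
Define
$$C^\flat=C^\sharp\cap\bigcap_{k\in K}k(h_{-m}^+\cap h_m^-).$$
This is convex and $K$-invariant, and it contains $C$.

We show that $K$ acts cocompactly on $C^\flat$. Consider a chain of disjoint hyperplanes separating $p\in C^\flat$ from $C$. The one nearest to $p$ crosses $C^\sharp$ but not $C$, so it crosses some $kL$. Since $kL$ meets $C$, the whole chain crosses $kL$. The chain thus separates two points of the finite set $k(L\cap h_{-m}^+\cap h_m^-)$, namely $\pi_{kL}(p)$ and a point of $\pi_{kL}(C)$. So its length is uniformly bounded. At most $\dim Y$ hyperplanes pairwise cross, so Dilworth's theorem bounds $d(p,C)$.

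\emph{Step 4: Closing up.} By \eqref{eq:far}, the carrier of $h_{\pm m}$ in $C^\sharp$ is $\Sigma_{\pm m}\times E$. Let $A^+$ be the side of $\Sigma_m\times E$ in $h_m^-$, and let $A^-$ be the side of $\Sigma_{-m}\times E$ in $h_{-m}^+$. For $k\in K-K_z$ we have $\pi(kA^\pm)\subset\pi(k\Pi)\subset B$. It follows that the sets $kA^+$ and $kA^-$, for $k\in K/K_z$, are pairwise disjoint and lie in $C^\flat$. We call them the \emph{attaching sets}. Since $z$ is straight, $z^N$ maps $\Sigma_{-m}\times E$ onto $\Sigma_m\times E$, and takes $A^-$ to the side opposite $A^+$.

Form a compact cube complex $Z$ from $K\backslash C^\flat$ by attaching $K_z\backslash(\Sigma_m\times E)$. The side $A^+$ is attached by inclusion, and the opposite side is attached to $A^-$ by $z^{-N}$. There is a natural map $Z\to G\backslash Y$.

A vertex $p\in C^\flat$ lies in at most one attaching set. The cubes of $C^\sharp$ at $p$ that are missing from $C^\flat$ all lie in the corresponding carrier, and these are exactly the cubes that have been restored in $Z$. So the link in $Z$ of the image of $p$ is the link of $p$ in the convex subcomplex $C^\sharp$. Hence $Z\to G\backslash Y$ is a local isometry.

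The group $\pi_1Z$ is an HNN extension of $K$ over $K_z$, with stable letter mapping to $z^N$. It therefore maps isomorphically onto $K_1$. The universal cover $\widetilde Z$ embeds in $Y$ as a core of $K_1$, and is a tree of translates of $C^\flat$. This proves (1) and (2).

For (3), take $v'=z^Nv$, the other cases being symmetric. If $v'\in[v,gv]$, then every path in $\widetilde Z$ from $gy_0$ to $C^\flat$ enters through $A^+$, so $\pi_{C^\flat}(gy_0)\in A^+$. Otherwise $\pi_{C^\flat}(gy_0)$ lies in $C$ or in another attaching set. For $m/4\le j\le m/2$, the hyperplane $h_j$ separates $A^+$ from $C$ and from all other attaching sets. In particular it crosses $C^\flat$, so it separates no vertex from its gate in $C^\flat$. This proves (3).
\end{proof}

\subsection{Attaching all active directions}

\begin{prop}\label{prop:enlarge}
There is a finite index subgroup $G_0\le G$ with the following property. Let $H\le G_0$ and $K'\le G$ be $Y$-convex, and let $g\notin HK'$. Then there is a subgroup $K\ge H$ that is convex in both $X$ and $Y$ and satisfies $g\notin KK'$.
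\end{prop}

\begin{proof}
Let $\WW$ be as in Proposition~\ref{prop:compare}. For $w\in\WW$, let $A(w)$ be the center of $Z(w)$. It is a centralizer, so by Lemma~\ref{lem:abelian} it has a finite index subgroup generated by finitely many straight directions of $Y$. We choose these for one $w$ in each conjugacy class and use conjugates for the others. The chosen directions then lie in finitely many conjugacy classes. Similarly, we choose $Y$-cores $D_w$ of $Z(w)$ with $D_{uwu^{-1}}=uD_w$.

For each chosen direction $z$, the elements of $Z(z)$ that act on $L_z$ as elements of $\gen z$ form a finite index subgroup of $Z(z)$. This subgroup is $X$-convex, and hence separable in $G$ \cite[Cor~7.9]{HW08}. So there is a finite index normal subgroup $G_0\le G$ such that $G_0\cap Z(z)$ acts on $L_z$ by elements of $\gen z$, for every chosen $z$.

\emph{Step 1: The directions of $\WW$ active for $H$ form finitely many $H$-conjugacy classes.} Let $C$ be a $Y$-core of $H$. By local finiteness, it suffices to show that $d(C,D_w)<M$ when $w$ is active.

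Take $f\in H\cap Z(w)$ with $\tau_w(f)\ne0$, and let $x_0,\dots,x_n$ be a shortest path from $C$ to $D_w$. As $f$ preserves $C$ and $D_w$, after passing to a power it fixes each hyperplane separating them. The pairs $(x_i,fx_i)$ are then parallel. If $n\ge M$, some $c\in G$ takes $(x_i,fx_i)$ to $(x_j,fx_j)$ with $i\ne j$. Then $c$ commutes with $f$, so $c\in Z(w)$ by Lemma~\ref{lem:component}. Thus $c$ preserves $D_w$, contradicting $d(x_i,D_w)\ne d(x_j,D_w)$.

Let $w_1,\dots,w_l$ represent these classes, and put $A_j=A(w_j)$. Call a subgroup $K$ \emph{admissible} if it is $Y$-convex, $H\le K\le G_0$, and:
\begin{enumerate}
\item[(i)] $g\notin KK'$;
\item[(ii)] each $w\in\WW$ that is active for $K$ has a $K$-conjugate in some $A_j$.
\end{enumerate}
Thus $H$ is admissible.

\emph{Step 2: If $K$ is admissible and $z$ is one of the chosen directions in $A_j$, then some admissible subgroup contains $K$ and a power of $z$.} We may assume $K\cap\gen z=1$. Let $C'$ be a core of $K'$ and let $y_0\in C'$. Choose $T_0$ and $N_0$ so that Lemma~\ref{lem:uniform}.(2) holds for $z$ and $C'$, and also for $z$ and every $D_w$. Apply Lemma~\ref{lem:attach} with $T>T_0+d(y_0,gy_0)$, taking $N$ to be a multiple of $N_0$ with $z^N\in G_0$. We show that $K_1=\gen{K,z^N}$ is admissible.

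For $f\in K_1$, let $\ell(f)$ be the distance from $v$ to $fv$ in the tree. If $\ell(f)>0$, let $kz^{\pm N}v$ be the neighbor of $v$ in $[v,fv]$, and put $z_f=kz^{\pm1}k^{-1}$ with the same sign. Then $z_f^N\in K_1$, and
$$\ell(z_f^{-N}f)=\ell(f)-1.$$

To prove (i), suppose that $gK'=fK'$ for some $f\in K_1$, and choose $f$ with $\ell(f)$ minimal. Then $\ell(f)>0$, since $g\notin KK'$. By Lemma~\ref{lem:attach}.(3), at least $T$ hyperplanes of $\HH(z_f)$ separate $y_0$ from $fy_0$. More than $T_0$ of them separate $gy_0$ from $fy_0$, and so cross $gC'=fC'$. Hence $z_f^N\in gK'g^{-1}$. Then $z_f^{-N}fK'=gK'$, contradicting minimality.

To prove (ii), let $w\in\WW$ be active for $K_1$. Consider all pairs $(w',f)$ in which $w'$ is a $K_1$-conjugate of $w$ and $f\in K_1\cap Z(w')$ has $\tau_{w'}(f)\ne0$. Choose one with $\ell(f)$ minimal. If $\ell(f)=0$, then $w'$ is active for $K$, and we are done.

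Suppose $\ell(f)>0$. We are free to conjugate the pair, and $K_1$ is transitive on vertices, so $f$ is hyperbolic on the tree and $v$ lies on its axis. By Lemma~\ref{lem:attach}.(3), at least $T$ hyperplanes of $\HH(z_f)$ separate $\{f^ny_0\}_{n\ge1}$ from $\{f^{-n}y_0\}_{n\ge1}$. These belong to $\HH(f)$, so they cross the $f$-invariant complex $D_{w'}$. Hence $z_f^{N_0}\in Z(w')$, and $z_f\in Z(w')$ by Lemma~\ref{lem:roots}. Minimality gives $\tau_{w'}(z_f^{-N}f)=0$, so $\tau_{w'}(z_f)\ne0$.

Thus a $K$-conjugate $w''$ of $w'$ commutes with $z$ and has $\tau_{w''}(z)\ne0$. Since $z\in A_j$, Lemma~\ref{lem:component} applied in $X$ gives
$$Z(w_j)\le Z(z)\le Z(w'').$$
So $w''$ commutes with all of $Z(w_j)$, which means that $w''\in A_j$. This proves (ii).

\emph{Step 3: Conclusion.} Apply Step 2 in turn to the finitely many chosen directions in $A_1,\dots,A_l$. We obtain an admissible subgroup $K$ containing a finite index subgroup of each $A_j$. By (ii), $K$ contains a power of each $w\in\WW$ that is active for it. So $K$ is $X$-convex by Proposition~\ref{prop:compare}.
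\end{proof}

\section{Specialness and separability}\label{sec:special}

\subsection{Criteria for specialness}
A subset of a group is \emph{separable} if it is closed in the profinite topology. The first result below is \cite[Thm~9.19]{HW08}. The second is \cite[Thm~A.1]{Rey23}; see also \cite[Prop~4.10]{She23}.

\begin{thm}\label{thm:criterion}
Let $Y$ be a cubulation of a torsion-free group. Then $Y$ is virtually special if and only if each hyperplane stabilizer is separable, and the product of the stabilizers of any two crossing hyperplanes is separable.
\end{thm}

\begin{thm}\label{thm:double}
If $X$ is a virtually special cubulation of $G$ and $K,K'\le G$ are $X$-convex, then $KK'$ is separable in $G$.
\end{thm}

\subsection{Specialness of the group implies specialness of the cubulation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication $(2)\Rightarrow(1)$ holds by definition. For the converse, we pass to a finite index subgroup and assume that $G$ has a special cubulation $X$. Hyperplane stabilizers of $Y$ and the trivial subgroup are $Y$-convex. So by Theorem~\ref{thm:criterion}, it suffices to show that $HH'$ is separable for all $Y$-convex subgroups $H,H'$.

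Let $G_0$ be as in Proposition~\ref{prop:enlarge}. The set $HH'$ is a finite union of two-sided translates of $(H\cap G_0)(H'\cap G_0)$, so we may assume $H,H'\le G_0$. Let $g\notin HH'$. Proposition~\ref{prop:enlarge} gives $K\ge H$, convex in both $X$ and $Y$, with $g\notin KH'$. Equivalently, $g^{-1}\notin H'K$. A second application gives an $X$-convex subgroup $K'\ge H'$ with $g^{-1}\notin K'K$.

By Theorem~\ref{thm:double}, the set $KK'$ is closed. It contains $HH'$ and does not contain $g$. Hence $HH'$ is separable.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:relhyp}]
Each peripheral subgroup has a core in $Y$ by \cite[Thm~1.1]{SW15}. If $Y$ is virtually special, then so is each of these cores. Conversely, if each peripheral subgroup is virtually compact special, then each core is a virtually special cubulation by Theorem~\ref{thm:main}. By \cite[Thm~1.2]{Rey23}, a cubulation of a relatively hyperbolic group is virtually special whenever the peripheral subgroups have virtually special cores.
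\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stature}]
By Theorem~\ref{thm:main}, $G$ is virtually compact special if and only if $Z$ is virtually special. A virtually special complex has the properties in (1) by \cite[Sec~6.3]{HuW24} and \cite[Sec~8]{BHS17}. In the setting of (2), virtual specialness of $Z$ is equivalent to finite stature by \cite[Thm~1.4]{HuW24}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
Suppose $X$ and $Y$ have the same convex cyclic subgroups. By Theorem~\ref{thm:main} we may pass to a finite index subgroup for which both are special. By symmetry, it suffices to show that each $Y$-convex subgroup $K$ is $X$-convex.

Let $w$ be a direction of $X$, and let $f\in K\cap Z(w)$ satisfy $\tau_w(f)\ne0$. Write a power of $f$ as $\prod z_i^{n_i}$, as in Lemma~\ref{lem:abelian}.(2) applied in $Y$. Each $z_i$ lies in $Z(f)\le Z(w)$, and $\tau_w(z_i)\ne0$ for some $i$.

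In $X$ we then have $\HH(w)\subset\HH(z_i)$. Since $\gen{z_i}$ is $X$-convex, Lemma~\ref{lem:gate} gives $\gen w\cap\gen{z_i}\ne1$. In $Y$ we have $\HH(z_i)\subset\HH(f)$, and these hyperplanes cross any core of $K$, so $K\cap\gen{z_i}\ne1$. Thus $K$ contains a power of $w$, and Proposition~\ref{prop:compare} applies.
\end{proof}

\end{document}
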